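\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\g{{\mathfrak g}}
\def\sl{{\mathfrak{sl}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Fourier coefficients on $G_2$ and periods over cubic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

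\begin{abstract}
The Fourier coefficients of automorphic forms on $G_2$ along the Heisenberg parabolic are indexed by cubic algebras. We prove that a globally generic cuspidal representation of $G_2$, over any number field, has a nonzero coefficient at every \'etale cubic algebra. We also prove that every cuspidal representation of $\GL_3$ has a nonzero period over the torus of every cubic field, against every compatible Hecke character. Thus the global obstruction in Waldspurger's theorem has no counterpart for $\GL_3$. Both proofs use a Rankin-Selberg integral that unfolds to the periods in question plus one Euler product. We show that this Euler product cannot satisfy the functional equation by itself.
\end{abstract}
\maketitle

\section{Introduction}
An automorphic form on the split group $G_2$ has Fourier coefficients along the Heisenberg parabolic, and the non-degenerate ones are indexed by \'etale cubic algebras \cite{GGS}. One says that a cuspidal representation $\pi$ \emph{supports} $E$ if the coefficient at $E$ is not identically zero on $\pi$. Which algebras does $\pi$ support? The question arises as soon as one tries to use these coefficients. For example, the Rankin-Selberg integrals of Gurevich-Segal \cite{GuS} and Segal \cite{Seg}, and the Dirichlet series that Pollack \cite{Pol} derives from them, depend on a choice of $E$, and they vanish unless $\pi$ supports $E$. Gan \cite[Theorem 3.1]{Gan} proved that $\pi$ supports at least one algebra, and Gan-Gurevich-Jiang \cite{GGJ} constructed cuspidal representations that support exactly one. For a given $\pi$ and a prescribed cubic field, we know of no earlier general result.

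Our first result answers the question for globally generic $\pi$: \emph{every} \'etale cubic algebra is supported (Theorem \ref{thm:G2}). There is no local hypothesis, and the ground field is an arbitrary number field. For half-integral weight forms, by contrast, the coefficients on a square class vanish when a central $L$-value does.

Our second result concerns torus periods. These are tied to Fourier coefficients on $G_2$ by exceptional theta correspondences; see for instance \cite{BHLS}. By Waldspurger \cite{Wal}, the period of a cuspidal representation of $\GL_2$ against a Hecke character of a quadratic field can vanish for a global reason, again the vanishing of a central $L$-value. We prove that this never happens for $\GL_3$ and a cubic field (Theorem \ref{thm:GL3}). In particular, no cuspidal representation of $\PGL_3$ is toroidal, in the sense of Zagier \cite{Zag}, for even one cubic field.

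The local models in both problems are not unique, so there is no formula in terms of $L$-values to appeal to. We argue instead as follows. We write down a Rankin-Selberg integral whose unfolding has two kinds of terms. Those of the first kind factor through the period attached to $E$. The remaining term comes from a nilpotent degeneration, and it is an Euler product of Whittaker integrals. If the period vanished, this Euler product would inherit the functional equation of the Eisenstein series. But it converges absolutely on both sides of the line of symmetry, and comparing it with a quadratic twist gives a contradiction.

Several ingredients are borrowed. On $\GL_3$ we use the Eisenstein series of type $D_4$ from \cite{GuS,Seg}, in the coordinates of \cite{Pol}, restricted to a different subgroup. The orbit structure there reflects the description of the minimal orbit of $\mathfrak{so}_8$ in terms of the basic affine space of $\SL_3$; see \cite{GK}. On $G_2$ we isolate one cubic field by multiplying by a theta function of \cite{GGJ}, much as Shimura \cite{Shi} isolates one square class. The final contradiction resembles the proof that the Selberg class is trivial in degree zero \cite{CG}.

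The method needs a Whittaker coefficient. It therefore says nothing about non-generic cusp forms, which include the modular forms of \cite{GGS,Pol}. By \cite{GGJ}, Theorem \ref{thm:G2} is false for some non-generic representations. We leave open whether an analogue holds for the tempered ones.

The paper is arranged as follows. Section \ref{sec:groups} describes the groups and contains an orbit computation. In section \ref{sec:FC} we define the coefficients, recall the theta functions, and state the theorems. Section \ref{sec:FE} proves the proposition on functional equations that both theorems rest on. The integral on $G_2$ is treated in section \ref{sec:G2}, and the integral on $\GL_3$ in section \ref{sec:GL3}.

\section{The groups $G_2$ and $G_E$}\label{sec:groups}
In this section we fix notation and compute the orbits needed in section \ref{sec:GL3}. Throughout, $F$ is a number field with adeles $\A$, and $\psi$ is a nontrivial character of $F\backslash\A$. We write $[R]=R(F)\backslash R(\A)$. At a finite place $v$, the uniformizer is $p=p_v$ and the residue field has $q=q_v$ elements. For a cubic field $E/F$, let $\rho_E$ be the two-dimensional Artin representation with $\zeta_E(s)=\zeta_F(s)L(s,\rho_E)$.

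\subsection{The parabolic subgroups of $G_2$}
Let $G$ be the split group of type $G_2$, with maximal torus $T$, short simple root $\alpha$ and long simple root $\beta$. The root subgroups are $U_\gamma=\{x_\gamma(r)\}$. The pair $(\alpha,\beta)$ identifies $T$ with $\GL_1^2$.

The Heisenberg parabolic $P=MN$ has $U_\alpha\subseteq M$, and $N$ is generated by the other five positive root subgroups. The second maximal parabolic $Q=LU$ has $U_\beta\subseteq L$. The center of $U$ is $C=U_{3\alpha+\beta}U_{3\alpha+2\beta}$. We identify $L$ with $\GL_2$ so that $t\in T$ becomes $\diag((\alpha+\beta)(t),\alpha(t))$. Then $\det=2\alpha+\beta$, and the modulus character of $Q$ is $|\det|^5$. Put $Q^0=\SL_2\ltimes U$.

\subsection{The group $G_E$}
Let $E$ be a cubic field. As in \cite[section 5.1]{Pol}, let $G_E$ be the quasi-split adjoint group of type $D_4$ with Lie algebra
\[\g_E=\sl_3\oplus E^0\oplus(V_3\otimes E)\oplus(V_3^\vee\otimes E).\]
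Here $E^0$ is the trace zero part of $E$. The standard bases of $V_3$ and $V_3^\vee$ are $v_i$ and $\delta_i$, and the $E_{ij}$ are matrix units. The Heisenberg parabolic $P_E$ is the stabilizer of the line through $E_{13}$. It acts on this line by a character $\nu$, and its modulus character is $|\nu|^5$. The map $g\mapsto g^{-1}E_{13}$ identifies $P_E\backslash G_E$ with the lines in the minimal nilpotent orbit.

Write $(a,b,c,d)$ for $aE_{12}+v_1\otimes b+\delta_3\otimes c+dE_{23}$, and $e^\#=\Nm(e)e^{-1}$ for $e\in E^\times$, with $0^\#=0$. The elements of this form that lie in the minimal orbit are the rank one elements \cite[section 2.3]{PolLL}. Because $E$ is a field, these are
\begin{equation}\label{eqn:rankone}
a(1,e,e^\#,\Nm e)\quad\text{and}\quad(0,0,0,a),\qquad a\in F^\times,\ e\in E.
\end{equation}

The connected subgroup of $G_E$ with Lie algebra $\sl_3\oplus E^0$ is
\[H=\{(g,e)\in\GL_3\times\mathrm{Res}_{E/F}\GL_1:\det g=\Nm e\}/\GL_1,\]
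where $(g,e)$ acts on $V_3\otimes E$ by $g\otimes e^{-1}$. Its center is anisotropic. Its diagonal torus consists of the elements
\[t(b,e)=(\diag(a,1,b^{-1}),e),\qquad a=b\Nm e.\]
Set $Y_1=(1,1,1,1)$. A direct computation gives
\begin{equation}\label{eqn:torus}
\big(x_{12}(r)\,t(b,e)\big)^{-1}Y_1=(ab)^{-1}\big(b(1,e,e^\#,\Nm e)-rE_{13}\big),
\end{equation}
where $x_{12}(r)=1+rE_{12}\in\SL_3$. Let $N'$ be the group of upper triangular unipotent matrices $n$ with $n_{12}=n_{23}$, and let $T'=\{t(a,1)\}$.

\subsection{Orbits}
\begin{lemma}\label{lem:orbits}
Let $Y=(X,\epsilon,A,B)\in\g_E$ be an $F$-point of the minimal orbit. One of the following holds.
\begin{enumerate}
\item The stabilizer in $H$ of the line through $Y$ fixes $Y$, and equals $\{(\iota(e),e)\}$ for some embedding $\iota:E\to M_3(F)$.
\item $Y$ is $H(F)$-conjugate to $Y_1$. The stabilizer of the line through $Y_1$ is $N'T'$, with $N'$ fixing $Y_1$ and $t(a,1)$ scaling it by $a$.
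\item $Y$ is $H(F)$-conjugate to $E_{13}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $\overline F$, identify $\g_E$ with $\wedge^2(V_3\oplus V_3^\vee\oplus\overline F^2)$, for the quadratic form $(v,\phi,a,b)\mapsto ab-\phi(v)$, so that $\sl_3\oplus E^0$ becomes $\mathfrak{gl}_3\oplus\mathfrak{so}_2$. Then $Y=(v,\phi,a,b)\wedge(v',\phi',a',b')$, where the two vectors span an isotropic plane. The $\mathfrak{gl}_3$-component of $Y$ is $v\otimes\phi'-v'\otimes\phi$, and its $\mathfrak{so}_2$-component is $ab'-a'b$. Up to nonzero constants, the images of $A$ and $B$ under the three embeddings $E\to\overline F$ are
\[(A_i)=(a'v-av',\ b'v-bv',\ \phi\wedge\phi'),\qquad (B_i)=(b'\phi-b\phi',\ a'\phi-a\phi',\ v\wedge v').\]
The generator of $\mathfrak{so}_2$ acts on the three copies of $V_3$ with weights $\pm(1,-1,0)$. Hence $ab'-a'b$ is a nonzero multiple of the difference of two conjugates of $\epsilon$.

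Suppose $\epsilon\neq0$. Its conjugates are distinct, so after scaling over $\overline F$ we can take $(a,b,a',b')=(1,0,0,1)$. Isotropy says that $\phi(v)=\phi'(v')=0$ and $\phi(v')+\phi'(v)=1$. Up to nonzero constants, $\phi(v')$ and $\phi'(v)$ are two conjugates of the element $\langle B,A\rangle\in E$, so both are nonzero. It follows that the $A_i$ form a basis, that $X$ is diagonal in this basis, and that the $B_i$ are multiples of the dual basis vectors. Thus $A$ defines an isomorphism $E\to V_3$, and so an embedding $\iota$. The stabilizer of $A$ is $\{(\iota(e),e)\}$, and it fixes $X$ and $B$. Since $H$ fixes $\epsilon$, we are in case (1).

Suppose $\epsilon=0$. We can take $a'=b'=0$, and then $\phi(v)=ab$ and $\phi(v')=\phi'(v)=\phi'(v')=0$. If $A=B=0$, then $X$ is nilpotent of rank one, which is case (3). Otherwise all the $A_i$ or all the $B_i$ are nonzero, so $ab$, $v'$ and $\phi'$ are nonzero. Then $X=v\otimes\phi'-v'\otimes\phi$ is regular nilpotent, with kernel spanned by $v'$ and image $\ker\phi'$. By Galois conjugation, $A\in\ker X\otimes E$ and $B\in(\mathrm{im}\,X)^\perp\otimes E$. After conjugating by $\SL_3(F)$, the element $Y$ is therefore of the form \eqref{eqn:rankone} with $e\neq0$. By \eqref{eqn:torus}, the diagonal torus permutes such elements simply transitively. An element of $H$ that stabilizes the line through $Y_1$ preserves the flag of $X$, so is upper triangular, and the stabilizer is as stated in (2).
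\end{proof}

\section{Fourier coefficients and torus periods}\label{sec:FC}
In this section we define the Fourier coefficients, recall the theta functions attached to a cubic field, and state the two theorems. By a cuspidal representation we mean the space of smooth vectors in an irreducible subspace of the cuspidal spectrum, with unitary central character.

\subsection{Cubic algebras and Fourier coefficients}
A binary cubic form $\xi=ax^3+bx^2y+cxy^2+dy^3$ over $F$ defines a character of $[N]$ by
\[\psi_\xi\big(x_\beta(r_0)x_{\alpha+\beta}(r_1)x_{2\alpha+\beta}(r_2)x_{3\alpha+\beta}(r_3)\big)=\psi(ar_3+br_2+cr_1+dr_0).\]
With suitable signs for the root elements, $M\simeq\GL_2$ acts on $\xi$ by linear substitution, twisted by $\det^{-1}$, and $U_\alpha$ acts by $x\mapsto x+ry$. The $M(F)$-orbits of forms with distinct roots correspond to \'etale cubic algebras, by $\xi\mapsto E_\xi$ \cite{GGS}. For an automorphic form $\varphi$, set
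\[\varphi_\xi(g)=\int_{[N]}\varphi(ng)\psi_\xi^{-1}(n)\,dn,\qquad W_\varphi(g)=\int_{F\backslash\A}\varphi_{y^3}(x_\alpha(r)g)\psi^{-1}(r)\,dr.\]
We write $\varphi_R$ for the constant term along a unipotent group $R$.

\begin{definition}
A cuspidal representation $\pi$ of $G(\A)$ \emph{supports} $E$ if $\varphi_\xi\neq0$ for some $\varphi\in\pi$ and some (equivalently, any) $\xi$ with $E_\xi\simeq E$. It is \emph{globally generic} if $W_\varphi\neq0$ for some $\varphi\in\pi$.
\end{definition}

\subsection{The theta functions}
Let $E$ be a cubic field, and let $\tau$ be the automorphic representation of $L(\A)=\GL_2(\A)$ attached to $\rho_E$. Let $J_v$ be the Langlands quotient of the normalized induction $\Ind_Q^G(\tau_v|\det|)$. The next proposition is drawn from \cite{GGJ,HMS,Kim,Zam}; we recall the argument.

\begin{proposition}\label{prop:theta}
There is a space $\Theta\simeq\otimes_vJ_v$ of automorphic forms on $G(\A)$ with the following properties.
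\begin{enumerate}
\item The map $\theta\mapsto\theta_U$ embeds $\Theta$ in $\Ind_Q^G(\tau|\det|^{-1})$.
\item $\theta_\xi=0$ unless $\xi$ is a scalar times the cube of a linear form, or $E_\xi\simeq E$.
\item $\theta_C=\theta_U$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take the leading Laurent coefficients at $s=1$ of the Eisenstein series induced from $\tau|\det|^s$. If $E/F$ is not Galois, $\tau$ is cuspidal. The long intertwining operator for $Q$ then has a simple pole, because $\mathrm{Sym}^3\rho_E\otimes\det\rho_E^{-1}$ contains the trivial representation once. If $E/F$ is cyclic, we have a Borel Eisenstein series. In the Gindikin-Karpelevich formula, only the roots $\alpha$ and $\alpha+\beta$ give poles, and only the two Weyl elements in the longest coset for $Q$ invert both. So the pole is double. In either case the constant term along $U$ of the leading coefficient comes from the long intertwining operator alone. Its local images are the $J_v$, which gives (1).

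Let $v$ be an unramified place, inert in $E$ and prime to $6$. By \cite{HMS} (see also \cite{GGJ}), $J_v$ is a summand of the restriction of the minimal representation of $G_E(F_v)$. Hence it has a $\psi_\xi$-equivariant functional only if $\xi$ is zero or comes from a rank one element. By \eqref{eqn:rankone}, $\xi$ is then $a\Nm(x+ey)$ or $ay^3$. So if $\theta_\xi\neq0$ and $\xi$ is not a scalar times a cube, then $\xi$ is irreducible over $F_v$ for almost all inert $v$. For two non-isomorphic cubic fields, some Galois element acts as a $3$-cycle on the first and trivially on the second. Chebotarev's theorem now gives (2).

By (2), $\theta_C=\sum_{d\in F}\theta_{dy^3}$. This is left invariant under $U_{\alpha+\beta}(\A)$ and $U_{2\alpha+\beta}(\A)$. It is also invariant under $L(F)$, hence under $U_\alpha(\A)$. This is (3).
\end{proof}

Put $\theta'=\theta_{-y^3}$. By (3), $\theta'$ is the Whittaker coefficient on $L$ of $\theta_U$, so it is left $U(\A)$-invariant. By (1), it is nonzero, and $\theta'=\prod_v\theta'_v$ for pure tensors.

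\subsection{The theorems}
\begin{theorem}\label{thm:G2}
A globally generic cuspidal representation of $G_2(\A)$ supports every \'etale cubic $F$-algebra.
\end{theorem}

Thus for such a representation, the hypothesis on Fourier coefficients in \cite{GuS} and \cite{Seg} holds for every choice of $E$.

\begin{theorem}\label{thm:GL3}
Let $\pi$ be a cuspidal representation of $\GL_3(\A)$, with central character $\omega$. Let $E\subseteq M_3(F)$ be a cubic field, and let $\chi$ be a Hecke character of $E$ with $\chi|_{\A^\times}=\omega^{-1}$. Then there is $\varphi\in\pi$ with
\[\int_{E^\times\A^\times\backslash\A_E^\times}\varphi(e)\chi(e)\,de\neq0.\]
\end{theorem}

\begin{corollary}
The restrictions to $\A_E^\times$ of the forms in $\pi$ are dense in $L^2(E^\times\backslash\A_E^\times,\omega)$.
\end{corollary}
\begin{proof}
The orthogonal complement of the restrictions is closed and translation invariant, so it is spanned by characters. By Theorem \ref{thm:GL3} it contains none.
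\end{proof}

\section{Euler products and the functional equation}\label{sec:FE}
In this section we show that an Euler product which converges too well cannot be a Rankin-Selberg integral. We also record the bounds on Satake parameters that will give the convergence.

\subsection{The Eisenstein series}
Let $(\mathbf G,\mathbf P,\nu)$ be either $(G,Q,\det)$ or $(G_E,P_E,\nu)$, and let $\eta$ be a Hecke character with $\eta^2=1$. A \emph{section} is a $K$-finite function $f_s$ on $\mathbf G(\A)$ with $f_s(pg)=\eta(\nu(p))|\nu(p)|^sf_s(g)$, whose restriction to the maximal compact subgroup $K$ does not depend on $s$. The Eisenstein series $\mathcal E(g,f_s)$ is meromorphic in $s$ and satisfies
\[\mathcal E(g,f_s)=\mathcal E(g,M(s)f_s),\]
where $M(s)$ is the intertwining operator from $s$ to $5-s$ \cite[IV.1]{MW}. Define
\begin{align*}
&d_v=L_v(s,\eta),&&n_v=L_v(s-4,\eta)&&\text{for }G,\\
&d_v=L_v(s,\eta)L_v(s-1,\rho_E\otimes\eta),&&n_v=L_v(s-4,\eta)L_v(s-3,\rho_E\otimes\eta)&&\text{for }G_E.
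\end{align*}
By the Gindikin-Karpelevich formula, $M_v(s)$ multiplies the spherical section by
\[\frac{n_v(s,\eta)\,\zeta_v(2s-5)}{d_v(s,\eta)\,\zeta_v(2s-4)}.\]
For $S$ large enough, the functional equation of Hecke $L$-functions gives
\[n^S(s,\eta)/d^S(5-s,\eta)=\prod_{v\in S}\gamma_v(s,\eta_v),\]
where $\gamma_v$ is a product of local gamma factors. At a finite place $\gamma_v$ is a function of $q_v^{-s}$.

\subsection{The main proposition}
Let $\mathbf H\subseteq\mathbf G$ be a reductive subgroup with anisotropic center. Suppose that the elements $\Psi$ of a restricted tensor product $\otimes_v\Sigma_v$ give rapidly decreasing functions on $[\mathbf H]$, and put
\[I(\Psi,f_s)=\int_{[\mathbf H]}\Psi(h)\mathcal E(h,f_s)\,dh.\]
This is meromorphic, and $I(\Psi,f_s)=I(\Psi,M(s)f_s)$.

\begin{proposition}\label{prop:main}
The following five conditions cannot all hold.
\begin{enumerate}
\item For every $\eta$, for pure tensors and for $\Re s$ large, $I(\Psi,f_s)=\prod_vI_v(\Psi_v,f_{v,s})$. Here $I_v$ is linear in $f_v$, it depends on $\eta$ only through $\eta_v$, and for finite $v$ it is a function of $q_v^{-s}$.
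\item For every $v$ and $\eta_v$, there are data for which $I_v$ is not identically zero.
\item For $v$ outside a finite set $S_0$ there is a power series $R_v(z)$ such that, for unramified $\eta_v$ and spherical data,
\[I_v=R_v(z)/d_v(s,\eta),\qquad z=\eta(p_v)q_v^{1-s}.\]
\item For some $\delta>0$ and $S_0$ large enough, $\sum_{v\notin S_0}\sup\{|R_v(z)-1|:|z|\leq q_v^{-3/2+\delta}\}<\infty$.
\item Infinitely many of the $R_v$ are not even functions of $z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose they all hold. Enlarge $S_0$ so that it contains the places dividing $2\infty$ and those where $E$ or $\psi$ ramifies, and so that each term in (4) is less than $1/2$. Choose $v_0\notin S_0$ with $R_{v_0}$ not even, and let $\ell$ be its residue characteristic.

By Dirichlet's theorem for ray classes, there is a prime element $\varpi$ of $F$, not dividing $\ell$ and prime to $S_0$, with these properties: it is a non-square unit at $v_0$, and it is a square at the places of $S_0$ and at the other places above $\ell$. Let $\eta_0$ be the character of $F(\sqrt\varpi)$. It ramifies only at the place $w=(\varpi)$, and it is trivial at the places of $S_0$. Put $S=S_0\cup\{w\}$. For $\eta\in\{1,\eta_0\}$, set
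\[D(s,\eta)=\prod_{v\notin S}R_v(\eta(p_v)q_v^{1-s}).\]
By (4), this is holomorphic and nowhere zero on the half-plane $\Re s>5/2-\delta$.

Fix data at $S_0$ for which $I_{S_0}=\prod_{v\in S_0}I_v$ is not identically zero. We use the same data at $S_0$ for both characters. For each $\eta$, also fix data at $w$ with $I_w\not\equiv0$. For any sections at the places of $S$, we have
\[I(\Psi,f_s)=I_{S_0}(f_s)\,I_w(f_s)\,D(s,\eta)/d^S(s,\eta).\]
Taking $\eta=1$ and spherical data at $w$ shows that $I_{S_0}$ continues meromorphically to $\Re s>5/2-\delta$, for every section. The same formula then shows this for $I_w$. The local intertwining operators send a section to a finite combination of sections with meromorphic coefficients. So on the strip $|\Re s-5/2|<\delta$ the functional equation reads
\[\frac{I_{S_0}(f_s)}{I_{S_0}(M(s)f_s)}\cdot\frac{I_w(f_s)}{I_w(M(s)f_s)}\cdot\frac{D(s,\eta)}{D(5-s,\eta)}=\frac{\zeta^S(2s-5)}{\zeta^S(2s-4)}\prod_{v\in S}\gamma_v(s,\eta_v),\]
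and none of the factors is identically zero. Divide the equation for $\eta_0$ by the equation for $1$. The zeta functions and all the factors at $S_0$ cancel, and the factors at $w$ have period $2\pi i/\log q_w$. Hence so does
\[\Delta(s)=\frac{D(s,\eta_0)\,D(5-s,1)}{D(s,1)\,D(5-s,\eta_0)}.\]

Write $\log D(s,\eta_0)-\log D(s,1)=\sum_{n\geq2}b_nn^{1-s}$. By (4) and Cauchy's estimates, this converges absolutely on $\Re s=5/2$. Therefore
\[\log\Delta(5/2+it)=\sum_{n\geq2}b_nn^{-3/2}(n^{-it}-n^{it}).\]
The left side is a bounded continuous logarithm of a periodic function, so it is periodic. By the uniqueness of almost periodic expansions, $b_n=0$ unless $n$ is a power of $q_w$. In particular $b_n=0$ when $n$ is a power of $\ell$. Only $v_0$ contributes to these coefficients, and we obtain $R_{v_0}(-z)=R_{v_0}(z)$. This contradicts the choice of $v_0$.
\end{proof}

\subsection{Satake parameters}
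The second bound below is of the type proved by Jiang \cite{Jia} in his work on Hypothesis H. We give the square sieve argument for the case we need.

\begin{lemma}\label{lem:RS}
Let $\Pi$ be an isobaric sum of unitary cuspidal representations of general linear groups, with Satake parameters $c_v$. Then $\sum_v|\tr c_v|^2q_v^{-1-\varepsilon}<\infty$ for all $\varepsilon>0$, and $\sum_v|\tr\wedge^2c_v|^2q_v^{-2+\delta_0}<\infty$ for some $\delta_0>0$.
\end{lemma}
\begin{proof}
Write $L^S(s,\Pi\times\widetilde\Pi)=\sum a(\mathfrak n)(\Nm\mathfrak n)^{-s}$. It converges for $\Re s>1$ \cite{JS}. By Cauchy's identity, $a(\mathfrak n)\geq0$, $a(\mathfrak p_v)=|\tr c_v|^2$ and $a(\mathfrak p_v^2)\geq|\tr\wedge^2c_v|^2$. This gives the first claim.

For $Y$ large, let $\mathcal P$ be the set of rational primes in $[Y,2Y]$, and put $\eta_\ell(\mathfrak n)=\left(\frac{\Nm\mathfrak n}{\ell}\right)$ for $\ell\in\mathcal P$. Fix a smooth $\phi\geq0$, compactly supported in $(0,\infty)$ and equal to $1$ on $[1,2]$. Consider
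\[\sum_{\mathfrak n}a(\mathfrak n)\,\phi(\Nm\mathfrak n/X)\,\Big|\frac1{|\mathcal P|}\sum_{\ell\in\mathcal P}\eta_\ell(\mathfrak n)\Big|^2.\]
The last factor is at least $1/4$ when $\mathfrak n$ is the square of a prime. For $\ell\neq\ell'$, the character $\eta_\ell\eta_{\ell'}$ ramifies where $\Pi$ does not. So the twisted Rankin-Selberg $L$-function is entire, and its conductor is $Y^{O(1)}$. By the convexity bound, the displayed sum is $O(X^{1+\varepsilon}/|\mathcal P|+X^{1/2}Y^{O(1)})$. Taking $Y$ to be a small power of $X$ gives a power saving, and the second claim follows by dyadic summation.
\end{proof}

\section{The Rankin-Selberg integral on $G_2$}\label{sec:G2}
In this section we prove Theorem \ref{thm:G2}. Let $\pi$ be globally generic. Until subsection \ref{subsec:reducible}, $E$ is a cubic field, and we suppose for a contradiction that $\pi$ does not support $E$.

\subsection{The global integral}
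For $\varphi\in\pi$ and $\theta\in\Theta$, and the Eisenstein series attached to $Q$, set
\[I(\varphi\theta,f_s)=\int_{[G]}\varphi(g)\theta(g)\mathcal E(g,f_s)\,dg.\]
We will verify the five conditions of Proposition \ref{prop:main}. Let $w\in M(F)$ represent the reflection in $\alpha$, chosen so that $\varphi_{\pm x^3}(g)=\varphi_{\pm y^3}(wg)$ for all automorphic forms.

\begin{proposition}\label{prop:unfoldG2}
For $\Re s$ large,
\[I(\varphi\theta,f_s)=\int_{N(\A)\backslash G(\A)}W_\varphi(g)\,\theta'(g)\,f_s(w^{-1}g)\,dg,\]
and the integral converges absolutely.
\end{proposition}
\begin{proof}
We begin with the convergence. The form $\varphi$ and its derivatives are bounded. Hence $|W_\varphi(tk)|\leq\Phi(\alpha(t),\beta(t))$ for $t\in T(\A)$ and $k\in K$, where $\Phi$ is a rapidly decreasing function at infinity times the characteristic function of a compact set at the finite places. The function $\theta'(tk)$ grows at most polynomially in $|\alpha(t)|^{\pm1}$ and $|\beta(t)|^{\pm1}$. Finally, for $\sigma=\Re s>2$,
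\[\int_\A|f_s(w^{-1}x_\alpha(r)tk)|\,dr\ll|\alpha(t)|\,|(\alpha+\beta)(t)|^{\sigma}.\]
Absolute convergence follows from the Iwasawa decomposition.

Let $T_1=\ker(3\alpha+\beta)$, so that $Q=Q^0\rtimes T_1$. Unfolding the Eisenstein series gives
\[I(\varphi\theta,f_s)=\int_{T_1(F)Q^0(\A)\backslash G(\A)}f_s(g)\int_{[Q^0]}(\varphi\theta)(hg)\,dh\,dg.\]
In the inner integral, apply Parseval's formula on $[C]$. The interchange of sum and integral is justified by the Cauchy-Schwarz inequality and the rapid decay of $\varphi$. The trivial character contributes $\varphi_C\theta_C=\varphi_C\theta_U$, whose integral over $[U]$ vanishes because $\varphi$ is cuspidal. The nontrivial characters form one $\SL_2(F)$-orbit. The character that is $\psi$ on $U_{3\alpha+\beta}$ and trivial on $U_{3\alpha+2\beta}$ has stabilizer $U_\beta(F)$. Collapsing this sum and applying Parseval's formula on $[N]$, we find that the inner integral is
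\[\int_{U_\alpha(F)N(\A)\backslash Q^0(\A)}\ \sum_{\xi=x^3+bx^2y+cxy^2+dy^3}\varphi_\xi(hg)\,\theta_{-\xi}(hg)\,dh.\]
If $E_\xi\simeq E$, then $\varphi_\xi=0$ by assumption. So by Proposition \ref{prop:theta}, only the forms $\xi=(x+ry)^3$ remain. They are permuted simply transitively by $U_\alpha(F)$, and $T_1$ fixes $x^3$. Thus
\[I(\varphi\theta,f_s)=\int_{T_1(F)N(\A)\backslash G(\A)}\varphi_{x^3}\theta_{-x^3}f_s\,dg=\int_{T_2(F)N(\A)\backslash G(\A)}\varphi_{y^3}(g)\theta'(g)f_s(w^{-1}g)\,dg,\]
where $T_2=wT_1w^{-1}=\ker\beta$. Expanding along $U_\alpha$ and using cuspidality gives $\varphi_{y^3}(g)=\sum_{t\in T_2(F)}W_\varphi(tg)$. The proposition follows.
\end{proof}

\subsection{The local integrals}
By uniqueness of Whittaker models, the integral is the product of the local integrals
\[I_v=\int_{N(F_v)\backslash G(F_v)}W_v(g)\,\theta'_v(g)\,f_{v,s}(w^{-1}g)\,dg.\]
This is condition (1). The next lemma is condition (2).

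\begin{lemma}
For every $v$ and $\eta_v$, some $I_v$ is not identically zero.
\end{lemma}
\begin{proof}
We drop the subscript $v$. Fix $s$ with large real part and $\theta$ with $\theta'(1)\neq0$, and suppose that $I=0$ for all $W$ and $f$. Let $Q'=wQw^{-1}$, and integrate first over $N\backslash Q'$ and then over $K$. By the bounds above, the inner integral is a continuous function on $K$. It is orthogonal to all sections, so it vanishes at the identity. In coordinates on the big cell of $Q'$, this says that
\[\int_T\int_{F^2}(W\theta')\big(t\,x_{-\alpha}(r)\,x_{-3\alpha-\beta}(u)\big)\,\mu(t)\,dr\,du\,dt=0\]
for all $W$, where $\mu$ is a fixed quasi-character.

Translate $W$ on the right by $x_\beta(z_1)x_{\alpha+\beta}(z_2)x_{3\alpha+2\beta}(z_3)$. By the commutator relations, this multiplies the integrand by $\psi(\beta(t)(z_1\pm3rz_2\pm uz_3))$. By injectivity of the Fourier transform, the integral over $\ker\beta$ vanishes for almost all $(\beta(t),r,u)$, and by continuity it vanishes at $(1,0,0)$. So $\int_{\ker\beta}W\theta'\mu=0$ for all $W$. Translating $W$ by $x_\alpha(z)$ multiplies this integrand by $\psi(\alpha(t)z)$. The same argument gives $W(1)\theta'(1)=0$ for all $W$, which is false.
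\end{proof}

\subsection{The unramified computation}
Let $v$ be a place where everything is unramified, and let $c=c_v\in G_2(\C)$ be the Satake parameter of $\pi_v$. Let $\lambda$ and $\mu$ be the highest weights of the $14$- and $7$-dimensional representations, and let $\chi_{m,n}$ be the character of highest weight $m\lambda+n\mu$. Write $a_1,a_2$ for the eigenvalues of Frobenius on $\rho_E$. Put $\epsilon=a_1a_2=\pm1$ and $h_n=\sum_{i=0}^na_1^ia_2^{n-i}$.

\begin{proposition}
Condition (3) holds with
\[R_v(z)=\sum_{m,n\geq0}\epsilon^m\,h_n\,\chi_{m,n}(c)\,z^{m+n}(1+z+\dots+z^m).\]
This is a rational function, and $z^5R_v(z)\to\epsilon$ as $z\to\infty$. In particular, it is not even.
\end{proposition}
\begin{proof}
Let $t\in T(F_v)$ have $\val\alpha(t)=m$ and $\val\beta(t)=n$. The Borel modulus character at $t$ is $q^{-10m-6n}$. By the Casselman-Shalika formula \cite{CS}, $W_v(t)=0$ unless $m,n\geq0$, and then $W_v(t)=q^{-5m-3n}\chi_{m,n}(c)$. By Proposition \ref{prop:theta}, $\theta'_v(t)$ is $|\det t|^{3/2}$ times the spherical Whittaker function of $\tau_v$. That is,
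\[\theta'_v(t)=q^{-3m-2n}\epsilon^mh_n.\]
The value $f_s(w^{-1}x_\alpha(r))$ is $1$ for $|r|\leq1$, and $(z/q)^k$ for $|r|=q^k>1$. Hence
\[\int_{F_v}f_s(w^{-1}x_\alpha(r)t)\psi(r)\,dr=q^{-m}(z/q)^{m+n}(1-z/q)(1+z+\dots+z^m).\]
In the Iwasawa decomposition of $I_v$ the powers of $q$ cancel, and $1-z/q=d_v^{-1}$. This gives the formula.

Let $\Delta_W$ be the Weyl denominator. For regular $c$, the Weyl character formula gives
\[R_v(z)=\frac1{\Delta_W}\sum_{u}\mathrm{sgn}(u)\,u\left(\frac{e^{\lambda+\mu}}{(1-\epsilon ze^\lambda)(1-\epsilon z^2e^\lambda)(1-a_1ze^\mu)(1-a_2ze^\mu)}\right),\]
with $u$ running over the Weyl group. As $z\to\infty$, the term in parentheses is asymptotic to $\epsilon z^{-5}e^{-\lambda-\mu}$. Since $\lambda+\mu$ is half the sum of the positive roots, and $-1$ is a Weyl element of sign $+1$, we get $z^5R_v(z)\to\epsilon$. Now multiply $R_v$ by the product of all Weyl conjugates of the denominator. The result is a polynomial in $z$ whose coefficients are regular functions of $c$, and whose leading coefficient is a nonzero constant. So the conclusion holds for singular $c$ too.
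\end{proof}

This proves conditions (3) and (5). For (4) we use the following known fact: there is an isobaric sum of unitary cuspidal representations, on $\GL_7(\A)$, whose Satake parameters are almost everywhere the images of the $c_v$. It comes from the theta lifts of a globally generic $\pi$ to $\PGSp_6$ and $\PGL_3$ \cite{GRS,GSa,HKT}, together with \cite{CKPSS}. See \cite[section 2.3]{Ge} for an account.

Let $\mathsf M_v\geq1$ be the spectral radius of $c_v$ in the adjoint representation. Then $|\chi_{m,n}(c_v)|$ is at most $\mathsf M_v^{m+n}$ times a fixed polynomial in $m$ and $n$. Therefore
\begin{equation}\label{eqn:Rbound}
|R_v(z)-1|\ll\mathsf M_v|z|\qquad\text{if }\mathsf M_v|z|\leq1/2,
\end{equation}
with an absolute implied constant. The eigenvalues of $c_v$ in the $7$-dimensional representation are $1$ and $u_i^{\pm1}$, with $u_1u_2u_3=1$. With $A=\sum u_i$ and $B=\sum u_i^{-1}$, we have
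\[\tr c_v=1+A+B,\qquad\tr\wedge^2c_v=AB+2(A+B).\]
So $A$ and $B$, and then the $u_i^{\pm1}$, are $O(1+|\tr c_v|+|\tr\wedge^2c_v|^{1/2})$. Hence
\[\mathsf M_v\ll1+|\tr c_v|^2+|\tr\wedge^2c_v|.\]
By Lemma \ref{lem:RS} and the Cauchy-Schwarz inequality, $\sum_v\mathsf M_vq_v^{-3/2+\delta}<\infty$ for small $\delta>0$. With \eqref{eqn:Rbound}, this is condition (4). We have contradicted Proposition \ref{prop:main}, so $\pi$ supports every cubic field.

\subsection{Algebras that are not fields}\label{subsec:reducible}
The remaining algebras are attached to $\xi_d=x^2y+dy^3$, with $d\in F^\times$. They can be reached through the Fourier-Jacobi coefficient of Ginzburg \cite{Gin}.

We first show that $\varphi_{\xi_0}\neq0$ for some $\varphi\in\pi$. Every form $cxy^2+d'y^3$ with $c\neq0$ lies in the $M(F)$-orbit of $\xi_0=x^2y$. If all these coefficients vanished, the constant term of $\varphi$ along $U_{2\alpha+\beta}C$ would be invariant under $U_{\alpha+\beta}(\A)$ and $L(F)$. It would then equal $\varphi_U=0$, which forces $W_\varphi=0$.

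The group $U/C$ is a three-dimensional Heisenberg group. Let $\omega_\psi$ be its Weil representation, on Schwartz functions $\phi$ on $U_\alpha(\A)$, with theta functions $\vartheta_\phi$. The functions
\[\mathcal F(h)=\int_{[U]}\varphi(uh)\overline{\vartheta_\phi(uh)}\,du\]
span a translation invariant space of smooth, rapidly decreasing, genuine functions on $[\widetilde{\SL}_2]$. Unfolding $\vartheta_\phi$ shows that, for every $d\in F$, the $d$-th Fourier coefficient of $\mathcal F$ along $U_\beta$ is
\[\int_\A\varphi_{\xi_d}(x_\alpha(r)h)\,\overline{\omega_\psi(h)\phi(r)}\,dr.\]
In particular, some $\mathcal F$ has a nonzero constant term.

Suppose that $\varphi_{\xi_d}=0$ on $\pi$ for some $d\neq0$. Then every $\mathcal F$ lies in the closed invariant subspace $\mathcal H$ of the genuine $L^2$-space that is orthogonal to the compactly supported Poincar\'e series of index $d$. The continuous spectrum is a direct integral of irreducible, pairwise inequivalent principal series, indexed by unitary Hecke characters up to inversion. So $\mathcal H$ is the sum of a discrete part and the integral over some measurable set of characters. For almost every character in this set, the Eisenstein series have vanishing $d$-th coefficient. But that coefficient is meromorphic in the character, and in the range of convergence it is a product of Jacquet integrals that is nonzero for a suitable section. So the set has measure zero. It follows that $\mathcal F$ is orthogonal to all unitary Eisenstein series, and by analytic continuation to all convergent ones. Then the constant term of $\mathcal F$ vanishes, a contradiction. This completes the proof of Theorem \ref{thm:G2}.

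\section{The Rankin-Selberg integral on $\GL_3$}\label{sec:GL3}
In this section we prove Theorem \ref{thm:GL3}. Suppose that the period vanishes on $\pi$. All embeddings $E\to M_3(F)$ are conjugate under $\GL_3(F)$, so it vanishes for each of them.

\subsection{The global integral}
For $\varphi\in\pi$, the function $\Psi(g,e)=\varphi(g)\chi(e)$ is a cusp form on $H(\A)$. Using the Eisenstein series on $G_E$, set
\[I(\Psi,f_s)=\int_{[H]}\Psi(h)\mathcal E(h,f_s)\,dh.\]
Choose $\gamma\in G_E(F)$ with $\gamma^{-1}E_{13}=Y_1$. Let $W$ be the Whittaker function of $\varphi$ for the character $n\mapsto\psi(n_{12}-n_{23})$.

\begin{proposition}
For $\Re s$ large,
\[I(\Psi,f_s)=\int_{N'(\A)\backslash H(\A)}W(g)\,\chi(e)\,f_s(\gamma h)\,dh,\qquad h=(g,e),\]
and the integral converges absolutely.
\end{proposition}
\begin{proof}
Unfold the Eisenstein series according to Lemma \ref{lem:orbits}. An orbit of type (1) contributes an integral of torus periods of translates of $\varphi$, which is zero by assumption. The orbit of type (3) contributes zero by cuspidality. The orbit of $Y_1$ contributes
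\[\int_{T'(F)N'(\A)\backslash H(\A)}\varphi_{N'}(g)\chi(e)f_s(\gamma h)\,dh.\]
By cuspidality, $\varphi_{N'}(g)=\sum_{a\in F^\times}W(\diag(a,1,a^{-1})g)$. This gives the formula, once we have absolute convergence.

Put $\|e\|=\prod_u\max(|e|_u,|e|_u^{-1})$, a product over the places of $E$. The adelic norm of $b(1,e,e^\#,\Nm e)$ is $(|ab|\,\|e\|)^{1/2}$ up to a bounded factor. Bound $W$ by a function $\Phi(a,b)$ as in Proposition \ref{prop:unfoldG2}. Use the Iwasawa decomposition and \eqref{eqn:torus}, and integrate over $r$. With $\sigma=\Re s$, the integral is dominated by
\[\int_{\A_E^\times}\int_{\A^\times}\Phi(a,b)\,|ab|^{(\sigma-3)/2}\,\|e\|^{(1-\sigma)/2}\,d^\times b\,d^\times e,\qquad a=b\Nm e.\]
At each place $|ab|_v\leq\max(|a|_v,|b|_v)^2$, so the inner integral is at most $\|e\|^{(1-\sigma)/2}$ times a Tate integral that does not depend on $e$. The integral over $e$ then converges for large $\sigma$.
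\end{proof}

\subsection{The local integrals}
The integral is a product of local integrals $I_v$ over $N'(F_v)\backslash H(F_v)$, which is condition (1) of Proposition \ref{prop:main}.

For condition (2), fix $s$ with large real part and suppose that $I_v=0$ for all data. By continuity it vanishes for all smooth sections. The $H(F_v)$-orbit of $\gamma$ in $(P_E\backslash G_E)(F_v)$ is a locally closed submanifold. So $f_s(\gamma h)$ can be any smooth function with the right equivariance and with compact support modulo $N'T'$. Hence
\[\int_{F_v^\times}W_v(\diag(a,1,a^{-1}))\,\mu(a)\,d^\times a=0\]
for all $W_v$, where $\mu$ is a fixed quasi-character. Translating $W_v$ by $x_{12}(r)$ multiplies the integrand by $\psi(ar)$. It follows that $W_v(1)=0$ for all $W_v$, which is false.

\subsection{The unramified computation}
Let $v$ be a place where everything is unramified and $\gamma$ is integral. Let $c=c_v\in\GL_3(\C)$ be the Satake parameter, and let $s_{m,n}$ be the character of $\GL_3(\C)$ with highest weight $(m,0,-n)$. For $t=t(b,e)$, put $m=\val a$ and $n=\val b$. Let $\kappa$ be the largest integer for which $p^{-\kappa}b(1,e,e^\#,\Nm e)$ is integral. Note that $\kappa\leq\min(m,n)$.

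\begin{proposition}
Condition (3) holds with $R_v(z)=R_v^*(z)/(1-a_1z)(1-a_2z)$, where $a_1,a_2$ are the eigenvalues of Frobenius on $\rho_E$ and
\[R_v^*(z)=\sum_{\substack{(b,e)\text{ modulo units}\\ \kappa\geq0}}s_{m,n}(c)\,\chi(e)\sum_{j=0}^{\kappa}z^{m+n-j}.\]
If $v$ is inert in $E$ and $c$ has eigenvalues $u_1,u_2,u_3$, then
\[R_v(z)=\frac{1+z}{\prod_{i\neq j}(1-zu_i/u_j)}.\]
\end{proposition}
\begin{proof}
As in \cite[section 5.1]{Pol}, the function $L_v(s,\eta)f_s(g)$ is the sum of $(z/q)^k$ over the integers $k$ for which $p^kg^{-1}E_{13}$ is integral. Put $k=m+n-j$. By \eqref{eqn:torus}, the integrality condition at $g=\gamma x_{12}(r)t$ is that $j\leq\kappa$ and $\val r\geq j$. The integral of $\psi(r)$ over this set is $q^{-j}$ if $j\geq0$, and zero otherwise. So
\[L_v(s,\eta)\int_{F_v}f_s(\gamma x_{12}(r)t)\psi(r)\,dr=q^{-m-n}\sum_{j=0}^\kappa z^{m+n-j}.\]
The Borel modulus character at $t$ is $q^{-2m-2n}$, and $W_v(t)=q^{-m-n}s_{m,n}(c)$. Thus $L_v(s,\eta)I_v=R_v^*(z)$, which is the first claim.

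If $v$ is inert, then $e=p^k$ with $m-n=3k$, and $\kappa=\min(m,n)$. Also $\chi(e)=(\det c)^{-k}$. So $s_{m,n}(c)\chi(e)$ runs over the irreducible characters of $\PGL_3(\C)$. The exponents $\max(m,n),\dots,m+n$ are the generalized exponents of the corresponding representation. Hence $R_v^*$ is the graded character of the ring of functions on the nilpotent cone of $\sl_3$, and by Kostant \cite{Kos},
\[R_v^*(z)=\frac{(1-z^2)(1-z^3)}{\det(1-z\,\mathrm{Ad}(c))}.\]
Dividing by $(1-a_1z)(1-a_2z)=1+z+z^2$ gives the second claim.
\end{proof}

At the inert places $R_v$ is a rational function of degree $-5$, so it is not even. This is condition (5).

Finally, let $\mathsf M_v=\max|u_i/u_j|$. Since $|\det c|=1$, the value $|s_{m,n}(c)|$ is at most $\mathsf M_v^{\max(m,n)}$ times a fixed polynomial in $m$ and $n$. For given $(m,n)$, the number of terms in $R_v^*$ is polynomially bounded, and each exponent of $z$ is at least $\max(m,n)$. So \eqref{eqn:Rbound} holds here too. Because $\pi_v$ is unitary, $|\tr c^{-1}|=|\tr c|$, and therefore $\mathsf M_v\ll1+|\tr c_v|^2$. Condition (4) now follows from the first bound of Lemma \ref{lem:RS}. We have again contradicted Proposition \ref{prop:main}, and Theorem \ref{thm:GL3} is proved.

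\end{document}
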